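\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newtheorem{Exa}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\hex}{\mathrm{hex}}

\begin{document}
\title[Enclosed volume and isoperimetry]{Enclosed Volume, Monodromy and the Isoperimetric Problem in $\T^2\times\R$}
\author{Claude}
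\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the enclosed volume of a periodic constant mean curvature surface through its area and traces of the monodromy of its associated family. The formula holds for period lattices of every rank and contains no Wess--Zumino--Witten term. We then study the set of flat tori $\T^2$ for which spheres, cylinders and pairs of planes are not the only isoperimetric surfaces in $\T^2\times\R$. We show that it is a single corner of the moduli space, cut off by a strictly convex curve. It contains an explicit neighbourhood of the hexagonal torus, and it contains no torus whose area is at least the square of its systole. The exact position of the curve remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Minkowski's identity $\A=3H\V$ ties together the area and the enclosed volume of a closed surface of constant mean curvature (CMC) $H$ in $\R^3$. It fails for surfaces in a quotient $\R^3/\Gamma$ by a lattice of translations. Heller, Heller and Traizet \cite[Theorem~2]{HHT} computed the defect: for $H=1$,
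\begin{equation}\label{eq:HHT}
\A-3\V=2\pi i\,K-3\,\V_\Sigma(\rho).
\end{equation}
Here $K$ is a curvature invariant of the associated family of flat connections, defined in a harmonic gauge, and $\V_\Sigma(\rho)$ is a Wess--Zumino--Witten (WZW) term. They give formulas for the right-hand side when $\Gamma$ has rank at most two, in which case the WZW term is zero.

Our first result dispenses with both the harmonic gauge and the WZW term. The surface always carries a canonical system of curves $a_j,b_j$ in which the $a_j$ have no period. If $M_{a_j},M_{b_j}$ are the monodromies of the associated family at $\lambda=e^{i\theta}$, then in every rank
\begin{equation}\label{eq:trace}
\A-3\V=\lim_{\theta\to0}\frac1{\theta^{3}}\sum_{j=1}^g\Big(\tr(M_{a_j}M_{b_j})-\tr(M_{a_j}M_{b_j}^{-1})\Big).
\end{equation}
We obtain this from a matrix-valued form of Minkowski's identity (Theorem~\ref{thm:mink}).

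The application of \eqref{eq:HHT} in \cite{HHT} is to the isoperimetric problem in
\[
M_\tau=\C/(\Z+\tau\Z)\times\R,\qquad
\tau=x+iy\in\mathcal D:=\{0\le x\le\tfrac12,\ y>0,\ |\tau|\ge1\}.
\]
Up to similarity, every product $\T^2\times\R$ is of this form. The torus has systole $1$ and area $y\ge\sqrt3/2$. Hauswirth, P\'erez, Romon and Ros \cite{HPRR} conjectured that the only isoperimetric surfaces in $M_\tau$ are spheres, cylinders and pairs of planes. A numerically computed surface of genus two in \cite[Section~6]{HHT} contradicts this for the hexagonal torus $\tau=e^{i\pi/3}$.

Our main result, Theorem~\ref{thm:main}, treats all lattices at once. There are a number $x_*\in(0,\frac12)$ and an increasing, strictly convex function $\psi$ on $[x_*,\frac12]$ with $\psi(x_*)=1$ such that
\begin{equation}\label{eq:corner}
\text{the conjecture fails in }M_\tau
\quad\Longleftrightarrow\quad
x\ge x_*\ \text{ and }\ |\tau|^2\le\psi(x).
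\end{equation}
Moreover,
\begin{equation}\label{eq:bounds}
x+0.50135<\psi(x)<1+x^2 .
\end{equation}
Thus the conjecture holds whenever $y\ge1$, and even whenever $y>y_0$ for some $y_0<1$. It fails whenever $1+|\tau|^2+|\tau-1|^2\le3.0027$. The counterexamples come from a competitor given by a formula, and its area can be checked by hand. We also show that in every $M_\tau$ the minimizers appear in the order spheres, cylinders, genus two, planes. Genus two can occur only for volumes between $\frac16$ and $\sqrt{7/6}\,y^2/\pi$ (Theorem~\ref{thm:phases}).

The key observation is that the least area enclosing the critical volume $y^2/\pi$, divided by $y$, is a concave function of the Gram matrix of the lattice. The hexagonal form is a vertex of the Ryshkov polyhedron from Voronoi's reduction theory, and this is why the conjecture breaks down there.

The conjecture was proved in \cite{HPRR} for $y>9\pi/16$. Milman \cite{Mil} obtained partial results for rectangular boxes, and in 2026 OpenAI \cite{OAI} and Deng, Li and Liu \cite{DLL} solved the isoperimetric problem in the cubic three-torus. Their theorem settles the rectangular tori. Its proofs rest on reflection symmetries which an oblique lattice does not have. We use the theorem as a black box, combined with Steiner symmetrization, and only for the upper bounds on $\psi$ and on the volume. Measured by hyperbolic area, the region $y>9\pi/16$ is about $54\%$ of $\mathcal D$, and the region $y\ge1$ is about $95\%$.

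We do not determine $\psi$. We expect the lower bound in \eqref{eq:bounds} to be close to the truth; see Remark~\ref{rem:open}.

Section~\ref{sec:mink} contains the proof of \eqref{eq:trace}. In Section~\ref{sec:genus2} we compare isoperimetric surfaces of genus two with nodoids and exclude them at small volume. Section~\ref{sec:lattice} deals with the dependence on the lattice, and Section~\ref{sec:hex} with the competitor. The main theorems are proved in Section~\ref{sec:iso}. The arithmetic for the competitor is carried out in Appendix~\ref{app}.

\section{The Minkowski formula in terms of monodromy}\label{sec:mink}

Let $\Sigma$ be a closed connected oriented surface of genus $g$, and let $f\colon\Sigma\to\R^3/\Gamma$ be a CMC immersion with $H\ne0$. Our conventions are $*du=dv$ in an oriented conformal coordinate $u+iv$, and
\begin{equation}\label{eq:cmc}
df\times df=2N\,dA,\qquad d{*df}=-H\,df\times df .
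\end{equation}
A round sphere with outward normal $N$ then has $H>0$.

\subsection{Adapted curves and the enclosed volume}
A canonical system of simple closed curves $a_1,b_1,\dots,a_g,b_g$ with $a_j\cdot b_j=1$ is called \emph{adapted} if $\int_{a_j}df=0$ for all $j$.

\begin{Lem}
Adapted systems exist.
\end{Lem}

\begin{proof}
By \eqref{eq:cmc} the forms $df_k\wedge df_l$ are exact. Hence the Poincar\'e dual of $f^*H^1(\R^3/\Gamma,\Z)$ is an isotropic subgroup of $H_1(\Sigma,\Z)$. It lies in a primitive Lagrangian subgroup, and every class in that subgroup has zero period. Extend a basis of the Lagrangian subgroup to a symplectic basis, and realize the latter by a canonical system of curves \cite[Chapter~6]{FM}.
\end{proof}

Fix an adapted system. The curve $f(a_j)$ lifts to a closed curve in $\R^3$, and we set
\[
P_j=\int_{b_j}df,\qquad F_j=\int_{a_j}\big(*df+H\,f\times df\big).
\]
The vector $F_j$ is the force of Korevaar, Kusner and Solomon \cite{KKS}. It does not depend on the lift.

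Cut $\Sigma$ along the $a_j$ to obtain a surface $\Sigma'$ of genus zero. Its fundamental group is generated by its boundary curves, so $f$ lifts to a map $\Sigma'\to\R^3$. The boundary of the image is $\sum_j\big(\alpha_j-(\alpha_j+P_j)\big)$, where $\alpha_j$ is a lift of $f(a_j)$. Choose $2$-chains $C_j$ in $\R^3$ with $\partial C_j=\alpha_j$. Then
\[
Z=f(\Sigma')-\sum_jC_j+\sum_j(C_j+P_j)
\]
is a cycle in $\R^3$. Let $\V$ be the algebraic volume of a $3$-chain bounded by $Z$. This chain projects to a chain in $\R^3/\Gamma$ with boundary $f(\Sigma)$, so $\V$ is the enclosed volume in the sense of \cite{HHT}. In rank three the enclosed volume is defined only modulo the covolume of $\Gamma$, and $\V$ is the representative selected by the curves $a_j$.

\subsection{The trace formula}
Identify $\R^3$ with $\mathfrak{su}(2)$ so that $\xi\eta=-\langle\xi,\eta\rangle\Id+\xi\times\eta$. For $H=1$ and $\lambda=e^{i\theta}$, the associated family of \cite[Proposition~1]{HHT} reads
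\[
\nabla^\theta=d+\frac{\sin\theta}2\,df+\frac{1-\cos\theta}2\,{*df}.
\]
Let $M_{a_j},M_{b_j}\in\mathrm{SU}(2)$ be its parallel transports along $a_j$ and $b_j$, based at their intersection point.

\begin{The}\label{thm:mink}
For a lattice $\Gamma$ of any rank and any adapted system of curves,
\begin{equation}\label{eq:tensor}
\int_\Sigma(\Id-N\otimes N)\,dA-2H\V\,\Id=-\sum_{j=1}^gF_j\otimes P_j .
\end{equation}
If $H=1$, then \eqref{eq:trace} holds.
\end{The}

\begin{proof}
Let $X(p)=Lp$ be a linear vector field on $\R^3$. Along $\partial\Sigma'$ the form $*df$ is the outward conormal times arclength. The first variation formula therefore gives
\[
\int_{\Sigma}\big(\tr L-\langle LN,N\rangle\big)\,dA
=2H\int_{\Sigma'}\langle X,N\rangle\,dA-\sum_j\Big\langle LP_j,\int_{a_j}*df\Big\rangle .
\]
The vector area of $C_j$ is $\frac12\int_{a_j}f\times df$. By the divergence theorem for $Z$,
\[
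\int_{\Sigma'}\langle X,N\rangle\,dA=\V\tr L-\frac12\sum_j\Big\langle LP_j,\int_{a_j}f\times df\Big\rangle .
\]
Since $L$ is arbitrary, \eqref{eq:tensor} follows.

Now let $H=1$. Fix $j$ and normalize the lift of $f$ to vanish at the base point. The parallel frame $G$ which equals $\Id$ there expands as $G=\Id-\frac\theta2f+\theta^2G_2+O(\theta^3)$, where
\[
dG_2=-\tfrac14{*df}+\tfrac14\,df\,f=-\tfrac14\big(*df+f\times df\big)-\tfrac18\,d|f|^2\Id .
\]
Hence
\[
M_{a_j}=\Id-\tfrac{\theta^2}4F_j+O(\theta^3),\qquad M_{b_j}-M_{b_j}^{-1}=-\theta P_j+O(\theta^2).
\]
The matrix $M_{b_j}-M_{b_j}^{-1}$ is trace-free, so
\[
\tr(M_{a_j}M_{b_j})-\tr(M_{a_j}M_{b_j}^{-1})=-\tfrac{\theta^3}2\langle F_j,P_j\rangle+O(\theta^4).
\]
The trace of \eqref{eq:tensor} is $2\A-6\V=-\sum_j\langle F_j,P_j\rangle$, and \eqref{eq:trace} follows.
\end{proof}

\begin{Rem}
The right-hand side of \eqref{eq:trace} depends only on the conjugacy class of the monodromy. It can therefore be read off from a DPW potential, also for triply periodic surfaces, once the signs are fixed by $M=\Id$ at $\theta=0$. Up to normalization, its summands are Goldman's brackets \cite{Gol} of the functions $\tr M_{a_j}$ and $\tr M_{b_j}$. For reflection-symmetric surfaces in a cube, the diagonal entries of \eqref{eq:tensor} are the flux identities used in \cite{DLL,OAI}.
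\end{Rem}

\begin{Exa}
A cylinder of radius $\frac12$ and length $l$ has $\langle F_1,P_1\rangle=-\pi l/2$. This gives $\A-3\V=\pi l/4$, in accordance with $\A=\pi l$ and $\V=\pi l/4$.
\end{Exa}

\section{Isoperimetric surfaces of genus two}\label{sec:genus2}

Let $I(V)=I_\tau(V)$ be the least perimeter of a set of volume $V$ in $M_\tau$. Round spheres, round cylinders and unions of horizontal planes will be called \emph{standard}. We use the following known facts.

\begin{enumerate}
\item[(F1)] For every $V>0$ the infimum $I(V)$ is attained. Every minimizer is bounded, and its boundary is an embedded, real analytic, stable CMC surface. This surface is standard, or connected of genus at least two \cite[Theorems~3, 5 and~7]{HPRR}.
\item[(F2)] A closed non-planar stable CMC surface in $\R^3/\Gamma$ has genus at most the rank of $\Gamma$ \cite[Theorem~2]{Ros07}. Hence a non-standard minimizer has genus two.
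\item[(F3)] A minimizer of genus two satisfies $H^2\A\le2\pi$ \cite[Theorem~7]{HPRR}.
\end{enumerate}

For $\tau\in\mathcal D$, the least area of a standard surface enclosing the volume $V$ is
\[
I_0(V)=\min\big\{(36\pi V^2)^{1/3},\ 2\sqrt{\pi V},\ 2y\big\}.
\]
It is attained by spheres up to $V_1=4\pi/81$, then by cylinders around shortest closed geodesics up to the critical volume $V_c=y^2/\pi$, and then by pairs of planes. Note that $V_1<\frac16<V_c$. Stretching the $\R$-factor shows that
\begin{equation}\label{eq:stretch}
I(V)\le I(kV)\le k\,I(V)\qquad(k\ge1).
\end{equation}
In particular, $I$ is continuous and nondecreasing.

\subsection{Comparison with nodoids}
Let $\Sigma$ be an isoperimetric surface of genus two, with outward normal $N$ and vertical component $n=N_3$. The maximum principle at a highest point gives $H>0$. By Alexandrov reflection, $\Sigma$ is symmetric about a horizontal plane, and its upper half $\Sigma_+$ is a graph over a domain $\Omega\subset\T^2$. We have $n>0$ on $\Sigma_+$ and $n=0$ on $\partial\Sigma_+$.

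The domain $\Omega$ has Euler characteristic $-1$. If it had genus zero, the periods of $\Sigma$ would span a lattice of rank at most one, and the lift of $\Sigma$ to the corresponding quotient would contradict (F2). So $\Omega$ is the complement of a disc. Let $\omega$ be its area.

The height function $z$ satisfies $\Delta z=-2Hn$, so $\partial\Omega$ has length $2H\omega$. The planar isoperimetric inequality for the disc, and the vertical entry of \eqref{eq:tensor}, give
\begin{equation}\label{eq:basic}
H^2\omega^2\ge\pi(y-\omega),\qquad\int_{\Sigma_+}(1-n^2)\,dA=H\V .
\end{equation}
For $0\le s<1$, let $m(s)=\int_{\{n>s\}}n\,dA$ be the area of the projection of $\{n>s\}$ to $\T^2$. Thus $m(0)=\omega$.

\begin{Pro}\label{pro:nodoid}
The function
\[
Q(s)=\frac{H^2m(s)^2}{1-s^2}+\pi\,m(s)
\]
is nonincreasing on $[0,1)$.
\end{Pro}

\begin{proof}
Since $n$ is analytic and nonconstant, $m$ is continuous and all but finitely many levels are regular. Let $s\in(0,1)$ be a regular level, let $\ell$ be the length of $\{n=s\}$, and put $w=1-s^2$.

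Let $K_\Sigma$ be the Gauss curvature. The Gauss map has degree $-1$, so $\int_{\{n>s\}}K_\Sigma\,n\,dA=-\pi w$. We integrate the equations $\Delta n=-(4H^2-2K_\Sigma)n$ and $\Delta z=-2Hn$ over $\{n>s\}$. As $|\nabla z|=\sqrt w$ on the boundary, we obtain
\[
\int_{\{n=s\}}|\nabla n|=4H^2m+2\pi w,\qquad 2Hm\le\sqrt w\,\ell .
\]
By the coarea formula and the Cauchy--Schwarz inequality,
\[
-m'=s\int_{\{n=s\}}\frac1{|\nabla n|}\ge\frac{s\,\ell^2}{4H^2m+2\pi w}\ge\frac{2sH^2m^2}{w\,(2H^2m+\pi w)} .
\]
This is the inequality $Q'\le0$.
\end{proof}

The argument follows the level set method of Talenti \cite{Tal}. On the piece of a nodoid between a neck and the next highest circle, $Q$ is constant.

\subsection{Small volumes}
The next proof refines the argument of \cite[Corollary~15]{HPRR}. The new ingredient is a lower bound for the variance of $n$, which is needed for tori close to the hexagonal one.

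\begin{Pro}\label{pro:small}
For every $\tau\in\mathcal D$, all minimizers of volume $\V\le\frac16$ are standard.
\end{Pro}

\begin{proof}
Suppose that one has genus two. Let $E=\A/2$ be the area of $\Sigma_+$, and let $b=\omega/E\le1$ be the mean value of $n$ on $\Sigma_+$. Comparison with a cylinder gives $E^2\le\pi\V$, so $E<0.724$. Also $y>0.866$.

By \eqref{eq:basic} and (F3), we have $y\le\omega+H^2\omega^2/\pi\le E(b+b^2)$. Hence $b+b^2>1.196$, and $b>0.7$.

Put $p=\pi/(H^2\omega)$ and $\mu=m(s)/\omega$. The inequality $Q(s)\le Q(0)$ reads $\mu^2\le(1-s^2)(1+p(1-\mu))$, and it implies $s^2\le(2+p)(1-\mu)$. So the part of $\Omega$ on which $n\le s$ has area at least $\omega s^2/(2+p)$. The function $(b-s)^2/s$ decreases on $(0,b]$, and therefore
\[
\int_{\Sigma_+}(n-b)^2dA\ge\int_{\Omega\cap\{n<b\}}\frac{(b-n)^2}{n}
\ge\int_0^b\Big(\frac{b^2}{s^2}-1\Big)\frac{\omega s^2}{2+p}\,ds=\frac{2\omega b^3}{3(2+p)} .
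\]
Inserting this into the second formula of \eqref{eq:basic}, we get
\begin{equation}\label{eq:three}
1\ge b^2+\frac{H\V}E+\frac{2b^4}{3(2+p)} .
\end{equation}

We estimate the last two terms by the first formula of \eqref{eq:basic}. First,
\[
\frac{H\V}E\ge\frac{HE}\pi\ge\frac{\sqrt{0.866-0.724\,b}}{\sqrt\pi\,b}\ge\frac{1.118-0.742\,b}{\sqrt\pi\,b}\ge\frac{0.63}b-0.42 .
\]
The third inequality holds at $b=0.7$ and at $b=1$, and hence in between by concavity. Since $b^2+0.63/b$ increases on $[0.7,1]$, the first two terms on the right of \eqref{eq:three} add up to at least $0.97$.

Second, $1/p\ge y/\omega-1\ge1.196/b-1$. So the last term of \eqref{eq:three} is at least
\[
\frac{2b^4(1.196-b)}{3(2.392-b)}\ge\frac{2b^4(1.196-b)}{3\cdot1.692}>0.04 .
\]
Here we used that $b^4(1.196-b)$ is log-concave and exceeds $0.119$ at both ends of $[0.7,1]$. Thus \eqref{eq:three} gives $1>1.01$, a contradiction.
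\end{proof}

\section{Dependence on the lattice}\label{sec:lattice}

\subsection{Concavity}
We transplant all problems to the single manifold $M=\R^2/\Z^2\times\R$. Let $q$ be a positive definite quadratic form on $\R^2$. For a set $E\subset M$ of finite perimeter with unit normal $\nu$, put
\[
\A_q(E)=\int_{\partial^*E}\sqrt{q(\nu_1,\nu_2)+\nu_3^2}\;dA,\qquad
\Psi(q)=\inf\big\{\A_q(E):|E|=1/\pi\big\}.
\]
A slab shows that $\Psi\le2$. For any $\tau$ in the upper half-plane, let
\[
q_\tau(\nu_1,\nu_2)=|\tau\nu_1-\nu_2|^2=|\tau|^2\nu_1^2-2x\,\nu_1\nu_2+\nu_2^2 .
\]
This form is affine in $(x,t)$, where $t=|\tau|^2$, and we also denote it by $q_{x,t}$. We write $q_\hex=q_{1/2,1}$.

The linear map $(s_1,s_2,s_3)\mapsto(s_1+\tau s_2,\,k\,y\,s_3)$ from $M$ to $M_\tau$ multiplies volumes by $ky^2$. It sends $E$ to a set of perimeter $y\,\A_{k^2q_\tau}(E)$. Consequently
\begin{equation}\label{eq:transplant}
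I_\tau(k\,y^2/\pi)=y\,\Psi(k^2q_\tau)\qquad(k>0).
\end{equation}

\begin{Pro}\label{pro:concave}
The function $\Psi$ is concave, continuous, nondecreasing and invariant under $\mathrm{GL}(2,\Z)$. For $\tau\in\mathcal D$ and $k>0$,
\begin{equation}\label{eq:sandwich}
\Psi(k^2q_\hex)\le\Psi(k^2q_\tau)\le\Psi\big(k^2\mu(\tau)\,q_\hex\big),\qquad
\mu(\tau)=\tfrac13\big(1+|\tau|^2+|\tau-1|^2\big).
\end{equation}
\end{Pro}

\begin{proof}
For fixed $E$, the function $q\mapsto\A_q(E)$ is concave and nondecreasing. The infimum inherits both properties, and a finite concave function on an open convex set is continuous. The group $\mathrm{GL}(2,\Z)$ acts on $M$ by volume-preserving linear maps, which gives the invariance.

For $\tau\in\mathcal D$ we have
\[
q_\tau\ge q_{x,1}=(\tfrac12+x)\,q_{1/2,1}+(\tfrac12-x)\,q_{-1/2,1},
\]
and $q_{-1/2,1}$ is equivalent to $q_\hex$. This proves the first inequality.

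Next, average $q_\tau$ over the subgroup of order three of $\mathrm{GL}(2,\Z)$ which preserves $q_\hex$. The result is a multiple of $q_\hex$. Up to sign, the subgroup permutes the vectors $(1,0)$, $(0,1)$, $(1,1)$ cyclically, and $q_\hex$ equals $1$ on each of them. So the multiple is $\mu(\tau)$. The second inequality now follows from concavity and invariance.
\end{proof}

By Proposition~\ref{pro:concave}, the set
\[
\mathcal C=\{q:\Psi(q)=2\}
\]
is convex and closed in the cone of positive definite forms. If it contains $q$, it contains every $q'\ge q$. By \eqref{eq:transplant}, we have $q_\tau\in\mathcal C$ exactly when planes minimize at the critical volume.

\begin{Lem}\label{lem:extreme}
If $q_\tau\in\mathcal C$ and $M_\tau$ has a minimizer of genus two with volume $V_c$, then $q_\tau$ is an extreme point of $\mathcal C$.
\end{Lem}

\begin{proof}
Let $E\subset M$ correspond to the minimizer. Suppose that $q_\tau=\frac12(q_++q_-)$ with distinct $q_\pm\in\mathcal C$. The Gauss map of $\partial E$ is onto, so $q_+(\nu_1,\nu_2)\ne q_-(\nu_1,\nu_2)$ on a nonempty open part of $\partial E$. The square root is strictly concave, and so
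\[
2\le\tfrac12\big(\A_{q_+}(E)+\A_{q_-}(E)\big)<\A_{q_\tau}(E)=2,
\]
which is absurd.
\end{proof}

\begin{Lem}\label{lem:limit}
Let $\tau_j\to\tau$ in $\mathcal D$, with $q_{\tau_j}\notin\mathcal C$ and $q_\tau\in\mathcal C$. Then $M_\tau$ has a minimizer of genus two with volume $V_c$.
\end{Lem}

\begin{proof}
Let $E_j$ be a minimizer of critical volume in $M_{\tau_j}$. Its area is less than the standard value $2y_j$, so it has genus two. By \eqref{eq:stretch} and Proposition~\ref{pro:small} its area exceeds $1$, so the mean curvatures are bounded by (F3). The boundaries are connected and have bounded area. By the monotonicity formula they lie in a slab of fixed height, after vertical translations.

We view the $E_j$ as subsets of $M$, with converging flat metrics. A subsequence converges in $L^1$ to a set $E\subset M_\tau$ of volume $V_c$, and
\[
2y=I_\tau(V_c)\le\Per(E)\le\liminf\Per(E_j)\le\limsup\Per(E_j)\le2y .
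\]
So $E$ is a minimizer and the perimeters converge. Hence $\partial E_j$ converges as a varifold to the smooth surface $\partial E$, with multiplicity one. By Allard's theorem \cite{All}, $\partial E_j$ is a graph over $\partial E$ for large $j$.
\end{proof}

\subsection{Tori of area one}
We now bring in the solution of the cubic problem.

\begin{The*}[{\cite[Theorem~1.1]{OAI}, \cite[Theorem~1.1]{DLL}}]
A subset of $\R^3/\Z^3$ of volume $v\le\frac12$ has perimeter at least $\min\{(36\pi v^2)^{1/3},\,2\sqrt{\pi v},\,2\}$. For $v=1/\pi$, equality holds only for slabs and round solid tubes.
\end{The*}

\begin{Pro}\label{pro:one}
Let $\tau=x+i$ with $x\in\R$. Then $q_\tau\in\mathcal C$, and all minimizers of volume $1/\pi$ in $M_\tau$ are standard.
\end{Pro}

\begin{proof}
Let $E$ be a minimizer of volume $1/\pi$, so that $\Per(E)\le2$. We show that $\Per(E)=2$ and that $\partial E$ does not have genus two. Recall that a connected analytic surface of genus two contains no flat open subset.

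\emph{The case $x=0$.} For $p\in\R^3/\Z^3$, let $h(p)$ be the number of preimages of $p$ in $E$, and let $E_k=\{h\ge k\}$. Then $\sum_k|E_k|=1/\pi$. By the coarea formula, $\sum_k\Per(E_k)$ is the total variation of $h$, which is at most $\Per(E)$.

The theorem above gives $\Per(E_k)\ge2\pi|E_k|$, with strict inequality if $0<|E_k|<1/\pi$. Hence $\Per(E)=2$, and $E_1$ is a slab or a tube. The image of $\partial E$ contains $\partial E_1$, so $\partial E$ has a flat open subset.

\emph{The general case.} The closed geodesics in the direction of $1\in\C$ fibre $M_\tau$ over $B=\R/\Z\times\R$. Locally on $B$, this fibration is a Riemannian product with a circle of length one. Let $l\colon B\to[0,1]$ be the length of $E$ in the fibres, and let
\[
E^*=\{(s,\beta)\in\R/\Z\times B:\ |s|<l(\beta)/2\}\subset M_i .
\]
This Steiner symmetrization preserves volume, and it does not increase the perimeter over any Borel subset of $B$; see \cite{MHH} and \cite[Section~3]{Ros05}. By the first case, $\Per(E^*)=\Per(E)=2$ and $E^*$ is a slab or a tube. In particular, the two perimeters agree over every Borel subset of $B$.

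If $E^*$ is a union of fibres, then so is $E$, and $\partial E$ consists of tori. Otherwise $E^*$ is a tube of radius $1/\pi$ orthogonal to the fibres. Choose a small disc in $\{0<l<1\}$ consisting of regular values of the projection $\partial E\to B$. Over this disc, $\partial E$ is the union of the graphs of functions $s_1,\dots,s_{2k}$ with $k\ge1$, and $\nabla l=\sum_j(-1)^j\nabla s_j$. Thus
\[
\sum_j\sqrt{1+|\nabla s_j|^2}\ge\sqrt{4k^2+|\nabla l|^2}\ge\sqrt{4+|\nabla l|^2}.
\]
The last expression is the area element of $\partial E^*$, so equality holds throughout. Hence $k=1$ and $\nabla s_2=-\nabla s_1=\frac12\nabla l$. Therefore $\partial E$ contains a piece of a round cylinder.
\end{proof}

\section{An explicit competitor for the hexagonal lattice}\label{sec:hex}

The competitor is a film pierced by one hole per period. Its profile is a nodoid, which would be exact if the Voronoi cell were a disc. We correct it by a harmonic term with sixfold symmetry. For the standard competitors to be beaten, this correction is essential.

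\begin{Pro}\label{pro:hex}
We have $\Psi(k^2q_\hex)<2$ for $k=1.00045$.
\end{Pro}

\begin{proof}
We rescale the hexagonal torus to have area $\pi$. Its Voronoi cell is a regular hexagon $\mathcal H\subset\C$, centred at $0$, whose inradius $\rho$ satisfies $\rho^2=\pi/(2\sqrt3)$. We take one edge to lie on the line $\Re p=\rho$. The systole is $2\rho$, and the critical volume becomes $\pi/(2\rho)$. We must find a set which is symmetric about the plane $z=0$, and whose upper half has volume $v=k\pi/(4\rho)$ and area less than $\pi$.

Let $a=1/\sqrt5$ and $H=\sqrt5/4$, and let $D_r$ be the disc $\{|p|<r\}$. For $a\le|p|\le1.1$, a range which covers $\mathcal H\setminus D_a$, put
\[
X(p)=H\big(|p|^{-2}-1\big)\,p .
\]
Then $\Div X=-2H$ and $|X|\le1$, and $X=p/a$ on $\partial D_a$. Let $\nu$ be the outer normal of $\partial\mathcal H$. Since $\mathcal H$ has area $\pi$, we have $\int_{\partial\mathcal H}\langle X,\nu\rangle=0$.

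Define a radial function $U\le0$ by
\[
\nabla U=\frac X{\sqrt{1-|X|^2}},\qquad U|_{\partial D_1}=0,
\]
and put $W=\sqrt{1+|\nabla U|^2}$. For constants $c$ and $h$, let
\[
\phi=c\Re p^6,\qquad u=\max\{U+\phi+h,\,0\}.
\]
The function $u$ has all the symmetries of $\mathcal H$, so it is continuous on the torus minus $D_a$. Our competitor is the set $\{|p|>a,\ |z|<u(p)\}$. The constant $c$ is fixed in Appendix~\ref{app}, in such a way that $|\phi|<0.03$ on $\mathcal H$. We choose $h$ so that $\int u=v$.

From $v\le\pi(h+0.03)$ we get $h>0.2$. Where $|p|$ lies between the inradius and the circumradius, we have $|X|<0.11$ and $\big||p|-1\big|<0.1$, so $|U|<0.02$. Hence $u>0$ on $\partial\mathcal H$.

The Hessian of $\xi\mapsto\sqrt{1+|\xi|^2}$ is at most the identity. So on $\{u>0\}$ we have
\[
\sqrt{1+|\nabla u|^2}\le W+\langle X,\nabla\phi\rangle+\tfrac12|\nabla\phi|^2
=\sqrt{1-|X|^2}+\langle X,\nabla u\rangle+\tfrac12|\nabla\phi|^2 .
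\]
Integration by parts gives
\[
\int_{\mathcal H\setminus D_a}\langle X,\nabla u\rangle=2Hv-\int_{\partial D_a}u+\int_{\partial\mathcal H}\langle X,\nu\rangle\,(U+\phi).
\]
The integral over $\partial D_a$ is the area of the vertical wall of the upper half. The area $E$ of the upper half therefore satisfies
\begin{equation}\label{eq:upper}
E\le2Hv+T_1+T_2+T_3,
\end{equation}
where
\begin{align*}
T_1&=\int_{D_1\setminus D_a}\sqrt{1-|X|^2},\\
T_2&=\Big(\int_{\mathcal H\setminus D_1}-\int_{D_1\setminus\mathcal H}\Big)\sqrt{1-|X|^2}+\int_{\partial\mathcal H}\langle X,\nu\rangle\,U,\\
T_3&=\int_{\partial\mathcal H}\langle X,\nu\rangle\,\phi+\tfrac12\int_{\mathcal H}|\nabla\phi|^2 .
\end{align*}
In Appendix~\ref{app} we show that
\begin{equation}\label{eq:numbers}
T_1<0.706738\,\pi,\qquad T_2<0.000054\,\pi,\qquad T_3<-0.000435\,\pi .
\end{equation}
Finally, $2Hv=k\pi\sqrt5/(8\rho)<0.293505\,k\pi<0.293638\,\pi$. Thus $E<0.999995\,\pi$.
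\end{proof}

\section{The isoperimetric problem in $\T^2\times\R$}\label{sec:iso}

\subsection{The order of the phases}

\begin{The}\label{thm:phases}
For every $\tau\in\mathcal D$ there are numbers
\[
\tfrac16\le V_2\le V_c\le V_3\le\sqrt{7/6}\;V_c
\]
such that every isoperimetric surface of volume $V$ in $M_\tau$ is
\begin{enumerate}
\item a sphere, if $V<V_1=4\pi/81$;
\item a cylinder around a shortest closed geodesic, if $V_1<V<V_2$;
\item a surface of genus two with area less than $I_0(V)$, if $V_2<V<V_3$;
\item a pair of planes, if $V>V_3$.
\end{enumerate}
If $q_\tau\in\mathcal C$, then $V_2=V_3=V_c$. Otherwise $V_2<V_c<V_3$. The ratio $V_3/V_c$ attains its maximum over $\mathcal D$ at the hexagonal torus.
\end{The}

\begin{proof}
Proposition~\ref{pro:small} gives (1), and it shows that $I=I_0$ on $(0,\frac16]$. Let $V_2$ be the largest $V\in[\frac16,V_c]$ with $I(V)=2\sqrt{\pi V}$.

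Proposition~\ref{pro:one} and \eqref{eq:sandwich}, applied to $\tau=\frac12+i$, show that $\frac76q_\hex\in\mathcal C$. By the first inequality in \eqref{eq:sandwich}, $\frac76q_\tau\in\mathcal C$ for every $\tau\in\mathcal D$. So there is a smallest volume $V_3$ with $I(V_3)=2y$, and $V_c\le V_3\le\sqrt{7/6}\,V_c$. The same inequality shows that $V_3/V_c$ is largest for the hexagonal torus.

By the definitions of $V_2$ and $V_3$, we have $I<I_0$ on $(V_2,V_3)$. This gives (3). The two alternatives correspond to $I(V_c)=2y$ and $I(V_c)<2y$.

For (4), compress a minimizer of volume $V>V_3$ vertically to the volume $V_3$. Its area, which is at most $2y$, decreases strictly unless its normal is vertical everywhere. Since $I(V_3)=2y$, the normal must be vertical.

For (2) we use the parallel surface argument of \cite{BP,HPRR}. The function $G(V)=I(V)^2-4\pi V$ is nonpositive on $[V_1,V_2]$ and vanishes at both ends. Suppose that it attains its minimum at an interior point $V_0$ at which some minimizer has genus two. Let $J(V)\ge I(V)$ be the area of the parallel surface enclosing the volume $V$. By Steiner's formula and the Gauss--Bonnet theorem, $(J^2)''=-16\pi/J<0$. But $J^2-4\pi V$ has a local minimum at $V_0$, a contradiction.

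If the minimum of $G$ were negative, all minimizers at such a point would have genus two. Hence $G\equiv0$. Then every interior point is a minimum point, so all minimizers there are standard.
\end{proof}

\subsection{The exceptional lattices}

\begin{The}\label{thm:main}
There are a number $x_*\in(0,\,0.49865)$ and a continuous, increasing, strictly convex function $\psi$ on $[x_*,\frac12]$, with $\psi(x_*)=1$ and
\[
x+0.50135<\psi(x)<1+x^2,
\]
such that the following holds for $\tau=x+iy\in\mathcal D$.
\begin{enumerate}
\item If $x<x_*$, or if $x\ge x_*$ and $|\tau|^2>\psi(x)$, then all isoperimetric surfaces in $M_\tau$ are spheres, cylinders or pairs of planes.
\item If $x\ge x_*$ and $|\tau|^2=\psi(x)$, then $I_\tau=I_0$. An isoperimetric surface of genus two exists for the volume $V_c$, and for no other volume.
\item If $x\ge x_*$ and $|\tau|^2<\psi(x)$, then for all volumes in an open interval around $V_c$ every isoperimetric surface has genus two, and $I_\tau<I_0$.
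\end{enumerate}
\end{The}

\begin{proof}
For $|x|<1$ let
\[
\psi(x)=\min\{t\ge1:\ q_{x,t}\in\mathcal C\}.
\]
By Proposition~\ref{pro:one}, the minimum exists and $\psi(x)\le1+x^2$. For $t\ge1$, we have $q_{x,t}\in\mathcal C$ if and only if $t\ge\psi(x)$. By Proposition~\ref{pro:concave}, $\psi$ is even and convex, and hence continuous.

Since $\psi(0)=1$ and $\psi\ge1$, there is a largest $x_*\in[0,\frac12]$ with $\psi(x_*)=1$. Then $\psi=1$ on $[-x_*,x_*]$, and $\psi$ increases strictly on $[x_*,\frac12]$.

If $\tau\in\mathcal D$ and $|\tau|^2\le x+0.50135$, then
\[
\mu(\tau)=\tfrac23\big(|\tau|^2-x+1\big)\le1.0009<1.00045^2 .
\]
So $q_\tau\notin\mathcal C$, by \eqref{eq:sandwich} and Proposition~\ref{pro:hex}. This proves that $\psi(x)>x+0.50135$ on $[0,\frac12]$, and therefore $x_*<0.49865$.

Statement (3) is part of Theorem~\ref{thm:phases}. In cases (1) and (2) we have $q_\tau\in\mathcal C$. Theorem~\ref{thm:phases} and Proposition~\ref{pro:small} then show that $I_\tau=I_0$, and that genus two can occur only at $V_c$.

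A point as in (2) is a limit of points as in (3). By Lemma~\ref{lem:limit} it has a minimizer of genus two, which proves (2). By Proposition~\ref{pro:one}, such a point cannot satisfy $y=1$. Hence $\psi(x)<1+x^2$ on $[x_*,\frac12]$, and taking $x=x_*$ gives $x_*>0$. By Lemma~\ref{lem:extreme}, the forms $q_{x,\psi(x)}$ with $x\in[x_*,\frac12]$ are extreme points of $\mathcal C$. So $\psi$ is strictly convex on this interval.

It remains to prove (1). If $t=|\tau|^2>\psi(x)$, then $q_\tau$ is the midpoint of $q_{x,t\pm\varepsilon}\in\mathcal C$ for small $\varepsilon>0$. If $t=1$ and $x<x_*$, it is the midpoint of $q_{x\pm\varepsilon,1}\in\mathcal C$. In both cases Lemma~\ref{lem:extreme} excludes a minimizer of genus two at $V_c$.
\end{proof}

\begin{Cor}
There is $y_0<1$ such that the conjecture of \cite{HPRR} holds for every torus with systole $1$ and area greater than $y_0$. There is an angle $\vartheta_*\in(60.08^\circ,90^\circ)$ such that, for a rhombic lattice with angle $\vartheta\in[60^\circ,90^\circ]$, the conjecture holds if and only if $\vartheta>\vartheta_*$.
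\end{Cor}

\begin{proof}
Take $y_0^2=\max_{[x_*,1/2]}\big(\psi(x)-x^2\big)$ and $\cos\vartheta_*=x_*$.
\end{proof}

\begin{Rem}\label{rem:open}
Two questions remain. We have not shown that the minimizers of genus two are the Lawson-type surfaces of \cite{HHT}. We have also not located the graph of $\psi$ within the bounds \eqref{eq:bounds}, and our proof gives no explicit value for $y_0$.

For the hexagonal torus, the computations in \cite[Section~6]{HHT} indicate that the Lawson-type surfaces beat the planes up to the volume $0.238873\approx1.00059\,V_c$. Proposition~\ref{pro:hex} reaches $1.00045\,V_c$. If these surfaces and their deformations are the true minimizers, one expects $\psi(x)\approx x+0.5018$. We have no proof of this.
\end{Rem}

\appendix
\section{Estimates for the competitor}\label{app}

We prove \eqref{eq:numbers}. We write $s=|p|^2$, so that $|X|^2=H^2(1-s)^2/s$, and we use
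\[
H^2=\tfrac5{16},\qquad\rho^2=0.906899682\ldots,\qquad\rho^4=\tfrac{\pi^2}{12}=0.822467033\ldots
\]
The boundary $\partial\mathcal H$ consists of twelve half-edges, each congruent to
\[
p=\rho\,(1+i\xi),\qquad0\le\xi\le1/\sqrt3 .
\]

\subsection{The radial term}
We have $1-|X|^2=\frac{25}{16}(s-\frac15)(1-\frac s5)/s$. All nonconstant terms in the Taylor series of $\sqrt{1-s/5}$ are negative. Hence
\[
\frac{T_1}\pi\le\frac54\Big(J_0-\frac{J_1}{10}-\frac{J_2}{200}-\frac{J_3}{2000}-\frac{J_4}{16000}\Big),\qquad
J_j=\int_{1/5}^1s^j\sqrt{1-\frac1{5s}}\,ds .
\]
Direct integration, and differentiation of $s^{j-1/2}(s-\frac15)^{3/2}$, give
\[
J_0=\frac2{\sqrt5}-\frac15\log(2+\sqrt5),\qquad(j+1)J_j=\Big(\frac45\Big)^{3/2}+\frac{2j-1}{10}\,J_{j-1}.
\]
With errors below $10^{-8}$,
\begin{gather*}
J_0=0.60570010,\qquad J_1=0.38805588,\qquad J_2=0.27731951,\\
J_3=0.21355038,\qquad J_4=0.17300540 .
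\end{gather*}
The bracket is less than $0.5653904$, so $T_1<0.706738\,\pi$.

\subsection{From the disc to the hexagon}
The field $X$ vanishes on $\partial D_1$, and $\Div(UX)=\langle X,\nabla U\rangle-2HU$. Since $\mathcal H$ and $D_1$ have the same area,
\[
T_2=\Big(\int_{\mathcal H\setminus D_1}-\int_{D_1\setminus\mathcal H}\Big)\gamma,\qquad\gamma=W-1-2HU .
\]

For $1\le s\le1.21$ we have
\[
|\nabla U|^2=\frac{H^2(s-1)^2}{s-H^2(s-1)^2}\le H^2(s-1)^2 .
\]
Hence $W-1\le\frac12H^2(s-1)^2$ and $|dU/ds|\le\frac12H(s-1)$, so that $\gamma\le H^2(s-1)^2$.

For $s\le1$ we have $W-1\ge\frac12|X|^2\ge\frac12H^2(s-1)^2$ and $|dU/ds|\ge\frac12H(1-s)$. So here $\gamma\ge H^2(s-1)^2$.

Let $S$ be the value of $s$ on $\partial\mathcal H$, as a function of the polar angle, and let $\langle\,\cdot\,\rangle$ denote the mean over this angle. Then
\[
\frac{T_2}\pi=\Big\langle\int_1^S\gamma\,ds\Big\rangle\le\frac{H^2}3\big\langle(S-1)^3\big\rangle .
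\]
From $S=\rho^2(1+\xi^2)$ one finds $\langle S\rangle=1$, $\langle S^2\rangle=\frac{10}9\rho^2$ and $\langle S^3\rangle=\frac{56}{45}\rho^4$. Thus
\[
\big\langle(S-1)^3\big\rangle=\tfrac{56}{45}\rho^4-\tfrac{10}3\rho^2+2<0.000516,
\]
and $T_2<0.000054\,\pi$.

\subsection{The harmonic correction}
On a half-edge, $\Re p^6=\rho^6R(\xi)$, where
\[
R=1-15\xi^2+15\xi^4-\xi^6=(1+\xi^2)(-\xi^4+16\xi^2-31)+32 .
\]
Using $\pi=2\sqrt3\,\rho^2$, we obtain
\begin{align*}
\int_{\partial\mathcal H}\langle X,\nu\rangle\Re p^6
&=12H\rho^6\int_0^{1/\sqrt3}\Big(\frac1{1+\xi^2}-\rho^2\Big)R\,d\xi=2\pi H\rho^4\beta_0,\\
\int_{\mathcal H}|\nabla\Re p^6|^2
&=36\,\rho^{12}\int_0^{1/\sqrt3}(1+\xi^2)^5\,d\xi=6\pi\rho^{10}\beta_1,
\end{align*}
with
\begin{align*}
\beta_0&=\tfrac{6112}{189}\rho^2-\tfrac{1316}{45}=0.083443\ldots,\\
\beta_1&=1+\tfrac59+\tfrac29+\tfrac{10}{189}+\tfrac5{729}+\tfrac1{2673}=1.837920\ldots
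\end{align*}
The value of $c$ which minimizes $T_3$ is $c=-H\beta_0/(3\rho^6\beta_1)=-0.0113\ldots$. Since $s<1.21$ on $\mathcal H$, this choice gives $|\phi|<0.03$. Finally, $3\rho^2\beta_1<5.0005$, and so
\[
\frac{T_3}\pi=-\frac{H^2\beta_0^2}{3\rho^2\beta_1}<-\frac5{16}\cdot\frac{0.08344^2}{5.0005}<-0.000435 .
\]

\end{document}
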